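\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\S}{\mathcal{S}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\IdM}{\mathbf{1}}
\newcommand{\dist}{\mathbf{d}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\Dt}{D_{\mathrm{t}}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
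\DeclareMathOperator{\dst}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\smallskip}

\begin{document}
\title{Scaling limits of symmetric thin shell matching energies\\ and approximation of bi-Sobolev homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Iglesias (arXiv:2009.01724) proposed a level set energy for matching two hypersurfaces which is unchanged when the shapes are swapped and the deformation is inverted. He left open its limit as the width of the narrow band tends to zero. We determine this $\Gamma$-limit, working throughout with bi-Sobolev homeomorphisms. When the volume regularization is kept fixed, we do so in every dimension. When it vanishes with the band, we obtain a pure surface energy in dimensions two and three, with no a priori bound on the deformations. For the stored energy and scaling used in the original computations, the latter result holds for all shapes if and only if the exponent of the matching penalty exceeds two. Its proof rests on an approximation theorem: a planar homeomorphism which belongs to $W^{1,p}$ together with its inverse, $1<p<\infty$, is a limit of diffeomorphisms with strong convergence in both directions. This answers a question of Iwaniec, Kovalev and Onninen.
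\end{abstract}

\section{Introduction}

We consider the problem of matching two compact $C^2$ hypersurfaces $\M_1,\M_2\subset\Omega\subset\R^d$, described by their signed distance functions, through a deformation $\phi$ of the surrounding domain. In the model of \cite{IRS18}, the distortion of the shapes and the mismatch of their curvatures are measured in a band of width $\sigma$ around $\M_1$. In \cite{Igl20} the same terms are also evaluated on $\phi^{-1}$ around $\M_2$. The resulting energy $E^\sigma$ is \emph{symmetric}: it does not depend on which of the two shapes is taken as the template. It contains a matching penalty with weight $\sigma^{-q}$ and a volume regularization with weight $\sigma^\theta$, and it is defined on homeomorphisms which lie in $W^{1,p}$, $p>d$, together with their inverses.

To justify such a model one wants to recover a problem on the hypersurfaces as $\sigma\to0$. The main theorem of \cite{Igl20}, Theorem 4.2 there, does this under two restrictions. The inverse terms and the requirement of injectivity are dropped, and $\theta=0$, so that the volume term survives in the limit. The regime $\theta=1$, which is the one used for computations, is treated only under an imposed bound on $\|D\phi\|_{L^p}$ \cite[Rem.~5]{Igl20}. The symmetric energy is left open, because its recovery sequences appeared to require a smooth approximation of bi-Sobolev homeomorphisms \cite[Rem.~7]{Igl20}.

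We remove both restrictions. For $\theta=0$, Theorem \ref{thm:zero} gives the $\Gamma$-limit of the symmetric energies for all $d\ge2$, $p>d$ and $q>0$. No approximation is needed here. Instead of modifying a deformation near $\M_1$, we cut the reference and deformed configurations open along the hypersurfaces and insert the bands (Lemma \ref{lem:insert}).

For $\theta>0$ all control in the bulk is lost in the limit. We show in Theorem \ref{thm:pos} that bounded energy still forces the traces on $\M_1$ to converge to a bi-Sobolev homeomorphism onto $\M_2$. For $d\in\{2,3\}$ the $\Gamma$-limit is the symmetric surface energy, on all such homeomorphisms in the homotopy classes that the ambient domain allows. With $\theta=1$ and $p=d+1$, as in the computations of \cite{Igl20}, our only condition on the parameters is $q>2$. Proposition \ref{prop:collapse} shows that it is sharp, since for $q\le2$ both shapes can be collapsed to points with bounded energy.

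In this second regime an approximation result is really used, because a limit map is given only on $\M_1$ and must be realized by invertible deformations of $\Omega$. However, it is needed only on the surfaces, and in two dimensions we can prove it. Theorem \ref{thm:approx} states that bi-Sobolev homeomorphisms of planar domains and of closed surfaces can be approximated strongly, together with their inverses, for every $1<p<\infty$. For $\theta>0$ and $d\ge4$ we lack the corresponding tool. There we prove compactness and the lower bound, but the upper bound only at traces of admissible deformations.

\subsection{Related work}

The scaling of the surface terms is that of nonlinear membranes \cite{LR95} and thin inclusions \cite{ABP88}, on which the proof in \cite{Igl20} is based. Our lower bound instead selects a single offset hypersurface in the band.

Planar $W^{1,p}$ homeomorphisms were approximated by diffeomorphisms in \cite{IKO11} for $p>1$ and in \cite{HP18} for $p=1$. The three-dimensional case is treated in the recent preprints \cite{OAI26}. None of these results controls the derivatives of the inverses. Whether this can be done was asked in \cite[Sec.~4]{IKO11}. To our knowledge, the answer was known only for bi-Lipschitz maps \cite{DP14} and for $p=1$ \cite{Pra17}. We reduce the case $1<p<\infty$ to the first of these. Successive replacements on cells go back to \cite{IKO11}, and the separate treatment of cells at Lebesgue points is used in \cite{DP14}.

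The extension that we place in each cell is due to Kovalev \cite{Kov12,Kov19}. He composed a normalized Riemann map with the inverse of a Beurling--Ahlfors extension, and used harmonic measure to obtain linear bounds for bi-Lipschitz data. Our contribution is to show that this extension also satisfies a linear Sobolev estimate, while its inverse is dominated by a maximal function. Sobolev estimates for other extensions, without control of the inverse, are found in \cite{HP18,KO21}. Bi-Sobolev extensions of circle homeomorphisms are studied in \cite{KO23}.

\subsection{Notation}
\begin{itemize}
\item $\Omega\subset\R^d$ is a bounded Lipschitz domain, $d\ge2$, and $m:=d-1$. We assume $p>d$, except in Section \ref{sec:approx}. The identity map and matrix are $\Id$ and $\IdM$.
\item $\dist_i$ is the signed distance to $\M_i$, positive at infinity, and $\N_r\M_i:=\{|\dist_i|\le r\}$. We fix $r_0>0$ such that $\dist_i$ is $C^2$ near $\N_{2r_0}\M_i\subset\Omega$, and always take $\sigma<r_0$.
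\item On that set, $\n_i:=\nabla\dist_i$, $\P_i:=\IdM-\n_i\otimes\n_i$ and $H_i:=D^2\dist_i$, and $\pi_i:=\Id-\dist_i\n_i$ is the projection onto $\M_i$. We write $X_i^t(y):=y+t\n_i(y)$ for $y\in\M_i$, and $\Dt$ for the tangential derivative. Then
\begin{equation}\label{eq:geom}
\n_i\circ X_i^t=\n_i,\qquad \Dt X_i^t=(\IdM+tH_i)\P_i,\qquad D\pi_i=(\IdM-\dist_iH_i)\P_i.
\end{equation}
\item $\S_i$ are the regularized shape operators of \cite[Sec.~2.2]{Igl20}. We use only that they are continuous, symmetric and positive definite on $\N_{2r_0}\M_i$.
\item $\B_0$ is the set of homeomorphisms $\phi$ of $\overline\Omega$ with $\phi=\Id$ on $\partial\Omega$ and $\phi,\phi^{-1}\in W^{1,p}(\Omega;\R^d)$. Both maps are differentiable almost everywhere and preserve null sets \cite{HK14}. Hence $\det D\phi>0$ almost everywhere, and this is the class used in \cite{Igl20}.
\item Constants $c,C>0$ may change from line to line, and $a\simeq b$ means $ca\le b\le Ca$. Integrals over hypersurfaces are with respect to $\mathcal H^m$.
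\end{itemize}

\section{Symmetric matching energies}\label{sec:energies}

\subsection{Narrow band and surface functionals}

Let $\eta\ge0$ be continuous, supported in $[-1,1]$ and with $\int\eta=1$, and put $\eta_\sigma:=\sigma^{-1}\eta(\cdot/\sigma)$. As in \cite[Sec.~4]{Igl20}, the stored energy $W:\R^{d\times d}\to[0,\infty)$ is polyconvex and satisfies
\[
c|A|^p-C\le W(A)\le C(1+|A|^p).
\]
It follows that $|W(A)-W(A')|\le C(1+|A|+|A'|)^{p-1}|A-A'|$. The membrane and bending densities add up to
\[
G_{12}(x,z,A):=W\big(\P_2A\P_1+\n_2\otimes\n_1\big)+W\big(\P_2\S_2^{1/2}\P_2A\P_1\S_1^{-1/2}\P_1+\n_2\otimes\n_1\big),
\]
where objects with index $1$ are evaluated at $x$ and those with index $2$ at $z$. For $z\notin\N_{2r_0}\M_2$ any nonnegative Borel extension of $G_{12}$ may be used.

On $\N_{2r_0}\M_1\times\N_{2r_0}\M_2$ this density is polyconvex in $A$ (see \cite[Lem.~2.2]{Igl20}) and depends on $A$ only through $\P_2A\P_1$. It satisfies
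\begin{equation}\label{eq:growth}
c|\P_2A\P_1|^p-C\le G_{12}(x,z,A)\le C(1+|\P_2A\P_1|^p).
\end{equation}
Moreover, for some modulus of continuity $\omega$ and all $\delta\le1$,
\begin{equation}\label{eq:cont}
|G_{12}(x,z,A)-G_{12}(x',z',A')|\le\omega(\delta)(1+|A|^p)
\end{equation}
whenever $|x-x'|+|z-z'|\le\delta$ and $|A-A'|\le\delta|A|$.

The non-symmetric energy of \cite{Igl20} is
\[
\E^\sigma_{12}[\phi]:=\int_\Omega\eta_\sigma(\dist_1)\Big(\sigma^{-q}|\dist_2\circ\phi-\dist_1|^2+G_{12}(x,\phi,D\phi)\Big)\dd x+\sigma^\theta\int_\Omega W(D\phi)\dd x.
\]
We define $G_{21}$ and $\E_{21}^\sigma$ by exchanging the indices. After a change of variables in its inverse terms, the symmetric energy of \cite{Igl20} reads
\[
E^\sigma[\phi]:=\E^\sigma_{12}[\phi]+\E^\sigma_{21}[\phi^{-1}]\quad\text{for }\phi\in\B_0,
\]
and we set $E^\sigma=+\infty$ outside $\B_0$.

Let $\B_\M$ be the set of homeomorphisms $u:\M_1\to\M_2$ with $u$ and $u^{-1}$ of class $W^{1,p}$. The limits will be expressed through
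\[
I_{12}[u]:=\int_{\M_1}G_{12}(y,u,\Dt u),\qquad I[u]:=I_{12}[u]+I_{21}[u^{-1}],\qquad V[\phi]:=\int_\Omega W(D\phi)+W(D\phi^{-1}).
\]
Here $D\phi^{-1}$ is the derivative of the inverse map. By \eqref{eq:growth}, $I_{12}$ is continuous under simultaneous uniform and strong $W^{1,p}$ convergence in $W^{1,p}(\M_1;\M_2)$. It is weakly lower semicontinuous, by the theorem of \cite{AF84} for quasiconvex integrands of $p$-growth applied in charts.

Not every $u\in\B_\M$ is compatible with the embeddings of the shapes. We denote by $\A$ the set of $u\in\B_\M$ homotopic to $h|_{\M_1}$ for some homeomorphism $h$ of $\overline\Omega$ with $h=\Id$ on $\partial\Omega$ and $h(\M_1)=\M_2$. No regularity is asked of $h$. This class contains the set of traces
\[
\mathcal T:=\B_\M\cap\{\phi|_{\M_1}\mid\phi\in\B_0\}.
\]

\subsection{Insertion of the narrow bands}

\begin{lem}\label{lem:insert}
Let $\phi\in\B_0$ with $u:=\phi|_{\M_1}\in\B_\M$. For small $\sigma$ there are $\phi_\sigma\in\B_0$, equal to $u$ on $\M_1$ and converging uniformly to $\phi$, such that for all $q$ and all $\theta\ge0$
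\[
E^\sigma[\phi_\sigma]=I[u]+\sigma^\theta V[\phi]+o(1)\quad\text{as }\sigma\to0.
\]
\end{lem}
\begin{proof}
Take $\chi$ smooth and nonincreasing with $\chi(0)=1$ and $\chi=0$ on $[r_0,\infty)$, and put
\[
T_i:=\Id+\sigma\sgn(\dist_i)\chi(|\dist_i|)\,\n_i.
\]
For small $\sigma$ this is a $C^1$ diffeomorphism of $\Omega\setminus\M_i$ onto $\Omega\setminus\N_\sigma\M_i$, with $|T_i-\Id|+|DT_i-\IdM|\le C\sigma$. Define
\[
\phi_\sigma:=T_2\circ\phi\circ T_1^{-1}\ \text{ outside }\N_\sigma\M_1,\qquad
\phi_\sigma(X_1^t(y)):=X_2^t(u(y))\ \text{ for }y\in\M_1,\ |t|\le\sigma.
\]
Extended by the identity, $\phi$ is a homeomorphism of $\R^d$ taking $\M_1$ onto $\M_2$, so $\dist_2\circ\phi$ and $\dist_1$ have the same sign. The two formulas therefore fit together continuously on $\{\dist_1=\pm\sigma\}$. Each piece is in $W^{1,p}$, hence so is $\phi_\sigma$. The same construction applied to $\phi^{-1}$ yields the inverse of $\phi_\sigma$. Thus $\phi_\sigma\in\B_0$, and it suffices to compute $\E^\sigma_{12}[\phi_\sigma]$.

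The matching term vanishes. At the point $X_1^t(y)$ of the band, \eqref{eq:geom} gives
\[
D\phi_\sigma=\big(\IdM+tH_2(u(y))\big)\Dt u(y)\big(\IdM+tH_1(y)\big)^{-1}+\n_2(u(y))\otimes\n_1(y).
\]
The Jacobian of $(y,t)\mapsto X_1^t(y)$ is $1+O(t)$. So by \eqref{eq:cont} the surface terms tend to $I_{12}[u]$, and the integral of $W(D\phi_\sigma)$ over the band is $O(\sigma)$. Its integral over the rest of $\Omega$ equals
\[
\int_\Omega W\big((DT_2\circ\phi)\,D\phi\,(DT_1)^{-1}\big)\det DT_1\dd x,
\]
which tends to $\int_\Omega W(D\phi)$ by dominated convergence.
\end{proof}

\section{Approximation of bi-Sobolev homeomorphisms in two dimensions}\label{sec:approx}

In this section $1<p<\infty$ is arbitrary, and bi-Sobolev means that a homeomorphism and its inverse are in $W^{1,p}$. For two such maps with the same domain and image we write
\[
\Delta(u,w):=\|u-w\|_{L^\infty}+\|u^{-1}-w^{-1}\|_{L^\infty}+\|Du-Dw\|_{L^p}+\|Du^{-1}-Dw^{-1}\|_{L^p}.
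\]
The singular set $\Sigma(u)$ consists of the points having no neighborhood on which $u$ is bi-Lipschitz.

\subsection{An extension with estimates in both directions}

Let $\D\subset\mathbb C$ be the unit disk and $\T$ its boundary. We recall two consequences of the theorems of Koebe and Beurling; see \cite[Chs.~1 and 4]{Pom92} and \cite{Kov12}. Let $\Phi$ map $\D$ conformally onto a Jordan domain $Y$, let $w\in\D$, and put $\zeta:=\Phi(w)$ and $\rho:=\dst(\zeta,\partial Y)$. Then
\begin{equation}\label{eq:koebe}
\rho\simeq(1-|w|)|\Phi'(w)|.
\end{equation}
If an arc $\gamma\subset\T$ has harmonic measure at least $c$ at $w$, then, with $C$ depending only on $c$,
\begin{equation}\label{eq:beurling}
\rho\le C\diam\Phi(\gamma),\qquad\dst(\zeta,\Phi(\gamma))\le C\rho.
\end{equation}

\begin{lem}\label{lem:ext}
To each positively oriented embedding $f\in W^{1,p}(\T;\mathbb C)$, whose image bounds the Jordan domain $Y$, one can associate a homeomorphism $F:\overline\D\to\overline Y$ which extends $f$, is locally bi-Lipschitz in $\D$, and has the following properties. The constants depend only on $p$.
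\begin{enumerate}
\item[(a)] $\int_\D|DF|^p\le C\int_\T|f'|^p$.
\item[(b)] For almost every $\zeta\in Y$, with $\rho=\dst(\zeta,\partial Y)$,
\[
|DF^{-1}(\zeta)|\le C\rho^{-1}\diam f^{-1}\big(\partial Y\cap B(\zeta,C\rho)\big).
\]
\item[(c)] If $f$ is Lipschitz near $w_0\in\T$, then $DF$ is bounded near $w_0$.
\item[(d)] If $f_k\to\Id$ uniformly and $f_k$ is bounded in $W^{1,p}$, then $DF_k\to\IdM$ in $L^p(\D)$, and $DF_k^{-1}\to\IdM$ in $L^\infty$ on compact subsets of $\D$.
\end{enumerate}
\end{lem}
\begin{proof}
\step{1}{Kovalev's construction.}
Put $\ee(z):=\exp(2\pi iz)$. Let $\Phi:\overline\D\to\overline Y$ be the Riemann map that agrees with $f$ at the three cube roots of unity. On $\R$ we then have $\Phi\circ\ee=f\circ\ee\circ g$, where $g$ is an increasing homeomorphism which fixes $\frac13\mathbb Z$ and satisfies $g(x+1)=g(x)+1$. In particular $|g-\Id|\le1/3$. For $z=x+iy$ with $y\ge0$, the Beurling--Ahlfors extension \cite{BA56} of $g$ is
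\[
\Psi(z):=\frac{\alpha+\beta}2+i(\alpha-\beta),\qquad\alpha:=\int_0^1g(x+sy)\dd s,\quad\beta:=\int_0^1g(x-sy)\dd s.
\]
It is the identity when $g$ is, so $|\Psi(z)-z|\le1$. For $y>0$ introduce
\begin{gather*}
J:=[x-y,x+y],\qquad J_-:=[x-y,x-y/2],\qquad J_+:=[x+y/2,x+y],\\
L:=|g(J)|,\qquad l:=\min\big(|g(J_-)|,|g(J_+)|\big).
\end{gather*}
Differentiation gives
\begin{align*}
y\alpha_x&=g(x+y)-g(x),& y\alpha_y&=g(x+y)-\alpha,\\
y\beta_x&=g(x)-g(x-y),& -y\beta_y&=\beta-g(x-y).
\end{align*}
These four numbers lie in $[l/2,L]$, and $y(\alpha_x+\beta_x)=L$. Since $\det D\Psi=\beta_x\alpha_y-\alpha_x\beta_y$, we get $|D\Psi|\le CL/y$ and $\det D\Psi\ge Ll/(2y^2)$. For $2\times2$ matrices $|A^{-1}|=|A|/|\det A|$, so
\begin{equation}\label{eq:BA}
|D\Psi|\le C\frac Ly,\qquad|(D\Psi)^{-1}|\le C\frac yl,\qquad|(D\Psi)^{-1}|^p\det D\Psi\le CL\,l^{1-p}y^{p-2}.
\end{equation}
The map $\Psi$ is a proper local $C^1$ diffeomorphism of the open half-plane, hence a diffeomorphism, and its boundary values are $g$. As $\Psi(z+1)=\Psi(z)+1$, it induces a homeomorphism $\widehat\Psi$ of $\overline\D$ with $\widehat\Psi\circ\ee=\ee\circ\Psi$ and $\widehat\Psi(0)=0$. We set
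\[
F:=\Phi\circ\widehat\Psi^{-1},
\]
which equals $f$ on $\T$.

Because $|\ee'(\Psi(z))|\simeq|\ee'(z)|$, the bounds \eqref{eq:BA} also hold for $D\widehat\Psi$ at $\ee(z)$. For $y\ge2$ we have $L\simeq l\simeq y$, so $\widehat\Psi$ is bi-Lipschitz near $0$. Thus $F$ is locally bi-Lipschitz in $\D$.

In the next two steps, $\zeta:=\Phi(\ee(z))$ and $\rho:=\dst(\zeta,\partial Y)$. By \eqref{eq:koebe}, $|\Phi'(\ee(z))|\simeq\rho/\min(y,1)$. The estimates \eqref{eq:beurling} apply to the image under $\ee$ of any subinterval of $[x-2y,x+2y]$ of length at least $y/2$.

\step{2}{Estimate for the inverse.}
Suppose $y\le1/12$. By \eqref{eq:beurling} there are $\xi_-\in[x-2y,x-y]$ and $\xi_+\in[x+y,x+2y]$ with $\Phi(\ee(\xi_\pm))\in B(\zeta,C\rho)$. Since $\xi_+-\xi_-\le1/3$ and $g$ fixes $\frac13\mathbb Z$, we have $L\le g(\xi_+)-g(\xi_-)\le2/3$. Hence the points $f^{-1}(\Phi(\ee(\xi_\pm)))=\ee(g(\xi_\pm))$ are at distance at least $cL$. On the other hand, $|DF^{-1}(\zeta)|\le CL/\rho$ by \eqref{eq:BA}. This proves (b) in this case.

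If $y\ge1/12$, then $L\le Cy$ and $|DF^{-1}(\zeta)|\le C/\rho$. Each of the three closed arcs between the cube roots of unity has harmonic measure at least $c$ at $\ee(z)$, so it contains a point mapped by $\Phi$ into $B(\zeta,C\rho)$. The map $f^{-1}\circ\Phi$ preserves these arcs, and a set meeting all three has diameter at least $c$. So (b) holds here as well.

\step{3}{Estimate for the direct map.}
On the part of $\D$ corresponding to $y\ge2$ we have $|DF|\le C\rho\le C\int_\T|f'|$. Let $y\le2$, and let $J_*$ be one of $J_\pm$ with $|g(J_*)|=l$. By \eqref{eq:beurling},
\begin{equation}\label{eq:rho}
\rho\le C\diam\Phi(\ee(J_*))\le C\int_{g(J_*)}|(f\circ\ee)'|.
\end{equation}
Thus $|DF(\ee(\Psi(z)))|\le C\rho/l$ is bounded by a multiple of the mean of $|(f\circ\ee)'|$ over $g(J_*)$. As $\ee(\Psi(z))\to w_0$ the arc $\ee(g(J))$ shrinks to $w_0$, which gives (c).

Define periodic non-atomic measures on $\R$ by $\nu(S):=|g(S)|$ and $\mu(S):=\int_{g(S)}|(f\circ\ee)'|^p$. From \eqref{eq:rho} and H\"older's inequality, $\rho^pl^{1-p}\le C\mu(J_*)$. By the choice of $J_*$ we also have $L\le2\nu(J\setminus J_*)$. For $\delta\le2$ let $\Lambda_\delta:=\ee(\Psi(\{0<y<\delta\}))$. Changing variables and using the last bound in \eqref{eq:BA},
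\[
\int_{\Lambda_\delta}|DF|^p\le C\int_0^\delta\!\!\int_0^1L\rho^pl^{1-p}\frac{\dd x\dd y}{y^2}\le C\sum_\pm\int_0^\delta\!\!\int_0^1\nu(J\setminus J_\pm)\,\mu(J_\pm)\frac{\dd x\dd y}{y^2}.
\]
The two terms are treated alike, so consider the one with $J_+$. By Fubini's theorem and periodicity it equals
\[
\int_{[0,1)}\int_\R\bigg(\iint_{\{0<y<\delta,\ \xi\in J_+,\ \xi'\in J\setminus J_+\}}\frac{\dd x\dd y}{y^2}\bigg)\dd\nu(\xi')\dd\mu(\xi),
\]
where $x$ now ranges over $\R$. The conditions force $0<\xi-\xi'\le2y<2\delta$ and $x+y/2\in(\xi',\xi]$. The innermost integral therefore vanishes unless $0<\xi-\xi'<2\delta$, and it is at most
\[
(\xi-\xi')\int_{(\xi-\xi')/2}^\infty\frac{\dd y}{y^2}=2.
\]
We obtain
\begin{equation}\label{eq:layer}
\int_{\Lambda_\delta}|DF|^p\le C\sup_{\xi\in\R}\big(g(\xi+2\delta)-g(\xi)\big)\int_\T|f'|^p,
\end{equation}
and $\delta=2$ gives (a).

\step{4}{Stability at the identity.}
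By Rad\'o's theorem \cite[Thm.~2.11]{Pom92}, the Riemann maps onto $Y_k$ which fix $0$ with positive derivative converge to $\Id$ uniformly on $\overline\D$. The M\"obius maps that restore our normalization then tend to $\Id$. So $\Phi_k\to\Id$ and $g_k\to\Id$ uniformly. The formulas of Step 1 show that $\Psi_k\to\Id$ uniformly, and that $D\Psi_k\to\IdM$ uniformly on $\{y\ge\delta\}$ for each $\delta>0$. Hence $DF_k$ and $DF_k^{-1}$ tend to $\IdM$ in $L^\infty$ on compact subsets of $\D$. For large $k$ the set $\Lambda_\delta$ contains the annulus $\{\exp(-\pi\delta)<|w|<1\}$, and by \eqref{eq:layer} the integral of $|DF_k|^p$ over it is at most $C\delta$. This proves (d).
\end{proof}

\subsection{Removal of the singular set}

Let $u:U\to U'$ be a sense-preserving bi-Sobolev homeomorphism of bounded planar open sets, and $v:=u^{-1}$. Let $Q\Subset U$ be an open disk or square of diameter $h$ with $u|_{\partial Q}\in W^{1,p}$. We apply Lemma \ref{lem:ext} to $u|_{\partial Q}$ after scaling, composing with a fixed bi-Lipschitz map if $Q$ is a square. This gives $F:\overline Q\to u(\overline Q)$ with
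\begin{equation}\label{eq:cell}
\int_Q|DF|^p\le Ch\int_{\partial Q}|\Dt u|^p,\qquad|DF^{-1}|\le C\,M\big(1_{O'}|Dv|\big)\ \text{ a.e. in }u(Q).
\end{equation}
Here $M$ is the Hardy--Littlewood maximal operator, and $O'\subset U'$ is any set containing the neighborhood of $u(Q)$ of radius $C\diam u(Q)$. To see the second bound, note that since $v$ is a homeomorphism, $\diam v(B(\zeta,r))\le\int_{\partial B(\zeta,s)}|Dv|$ for almost every $s\in(r,2r)$. Therefore
\[
\diam v(B(\zeta,r))\le\frac1r\int_{B(\zeta,2r)}|Dv|,
\]
and (b) applies. We will use only cells small enough for $O'$ to exist.

The \emph{replacement} of $u$ in $Q$ is the homeomorphism $\tilde u$ equal to $F$ in $Q$ and to $u$ elsewhere. The differences $F-u$ and $F^{-1}-v$ are in $W^{1,p}$, the second one by the maximal theorem. They are continuous up to the boundaries of $Q$ and $u(Q)$ and vanish there, so their extensions by zero are in $W^{1,p}$. Thus $\tilde u$ is bi-Sobolev. If $x\in\partial Q\setminus\Sigma(u)$, then (c) and (b) bound $D\tilde u$ near $x$ and $D\tilde u^{-1}$ near $u(x)$. Consequently
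\begin{equation}\label{eq:sing}
\Sigma(\tilde u)\subset\Sigma(u)\setminus Q.
\end{equation}
Finitely many disjoint cells can be treated one after another. Since $F$ depends only on the boundary values, which do not change, \eqref{eq:cell} holds in each cell with the original $u$ and $v$.

\begin{prop}\label{prop:remove}
Let $u$ be as above, and let $K\subset O\Subset U$ with $K$ compact and $O$ open. There are bi-Sobolev homeomorphisms $w:U\to U'$, with $\Delta(u,w)$ as small as we wish, such that $w=u$ outside $O$ and $\Sigma(w)\subset\Sigma(u)\setminus K$.
\end{prop}
\begin{proof}
Fix $\eps>0$. The uniform terms in $\Delta$ are controlled by taking all cells small, so we discuss only the derivatives. For a bi-Sobolev map $w$ write
\[
\mathcal D(w,S):=\int_S|Dw|^p+\int_{w(S)}|Dw^{-1}|^p.
\]

\step{1}{Disks at regular points.}
Let $U_+$ be the set where $u$ is differentiable with positive Jacobian. Then $u(U_+)$ is the corresponding set for $v$, and $u$ and $v$ preserve null sets between these two sets. Planar bi-Sobolev maps are differentiable almost everywhere, and their derivative vanishes almost everywhere on the zero set of the Jacobian \cite{HK14,Pra17}. Hence $\mathcal D(u,U\setminus U_+)=0$, and $\mathcal D(u,\cdot)$ vanishes on null sets.

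For almost every $x\in O\cap U_+$, the points $x$ and $u(x)$ are $L^p$ Lebesgue points of $Du$ and $Dv$, with values $A:=Du(x)$ and $A^{-1}$. For such $x$ let
\[
u_r(\xi):=(rA)^{-1}\big(u(x+r\xi)-u(x)\big).
\]
As $r\to0$, $u_r\to\Id$ locally uniformly, and $Du_r$ and $Du_r^{-1}$ tend to $\IdM$ in $L^p_{\rm loc}$. By Fubini's theorem, $u_r|_\T$ is bounded in $W^{1,p}$ along some sequence $r\to0$. Let $F_r$ be its extension from Lemma \ref{lem:ext}. By (d), $\|DF_r-Du_r\|_{L^p(\D)}\to0$. By \eqref{eq:cell} and the maximal theorem, the functions $|DF_r^{-1}|^p$ are equi-integrable. So (d) also gives $\|DF_r^{-1}-Du_r^{-1}\|_{L^p(u_r(\D))}\to0$.

Undoing the affine changes of variables, which do not affect \eqref{eq:sing}, we find arbitrarily small disks $Q$ centered at $x$ with a replacement satisfying
\[
\int_Q|DF-Du|^p+\int_{u(Q)}|DF^{-1}-Dv|^p\le\eps|Q|.
\]
By Vitali's theorem, countably many disjoint such disks in $O$ cover almost all of $O\cap U_+$. Choose finitely many, with union $\mathcal Q$, such that $\mathcal D(u,O\setminus\mathcal Q)<\eps$, and replace $u$ in them to obtain $u_1$. Then
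\[
\|Du_1-Du\|_{L^p}^p+\|Du_1^{-1}-Dv\|_{L^p}^p\le\eps|O|,\qquad\Sigma(u_1)\subset\Sigma(u)\setminus\mathcal Q.
\]
The compact set $K_1:=K\setminus\mathcal Q$ has an open neighborhood $O_1\subset O$ with $\mathcal D(u_1,O_1)<\eps$.

\step{2}{Three grids.}
Consider the translates $\Gamma$ of a square grid of small mesh $h$. By Fubini's theorem, for a set of translates of positive measure, $u_1$ is of class $W^{1,p}$ along $\Gamma\cap O_1$ and
\[
h\int_{\Gamma\cap O_1}|\Dt u_1|^p\le4\int_{O_1}|Du_1|^p.
\]
Choose such a grid $\Gamma_1$, and replace $u_1$ in all its squares whose closure meets $K_1$. For small $h$ these squares lie in $O_1$, and \eqref{eq:cell} holds with $O'=u_1(O_1)$. Summing the first bound in \eqref{eq:cell}, and applying the maximal theorem to the second, we see that the new map $u_2$ satisfies
\[
\mathcal D(u_2,O_1)\le C\,\mathcal D(u_1,O_1),\qquad\Sigma(u_2)\cap K_1\subset\Gamma_1,
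\]
with $C$ depending only on $p$.

Repeat this for $u_2$, with a grid $\Gamma_2$ having no line in common with $\Gamma_1$. By \eqref{eq:sing}, the singular points of the resulting map in $K_1$ lie in the finite set $\Gamma_1\cap\Gamma_2\cap K_1$. A third round, with a grid avoiding this set, produces $w$ with $\Sigma(w)\subset\Sigma(u_1)\setminus K_1\subset\Sigma(u)\setminus K$. Finally, $w=u_1$ outside $O_1$ and $\mathcal D(w,O_1)\le C^3\eps$. So the derivatives of $w^{\pm1}$ and $u_1^{\pm1}$ differ by $O(\eps^{1/p})$ in $L^p$.
\end{proof}

\subsection{Piecewise affine maps and their ambient extensions}

For $d\in\{2,3\}$, fix closed polyhedral hypersurfaces $\K_i$ which are small Lipschitz normal graphs over $\M_i$, and such that $\pi_i$ is a $C^1$ embedding on each face \cite[Ch.~IV]{Whi57}. Moving points along normals gives bi-Lipschitz homeomorphisms $\tau_i$ of $\Omega$, equal to $\Id$ near $\partial\Omega$ and to $\pi_i$ on $\K_i$. We call a homeomorphism $w:\M_1\to\M_2$ piecewise linear (PL) if $\tau_2^{-1}\circ w\circ\tau_1:\K_1\to\K_2$ is so.

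We use three known planar results. In each of them the image is preserved and the approximation is in the sense of $\Delta$.
\begin{itemize}
\item[(A1)] A sense-preserving bi-Lipschitz map of a bounded open set is a limit of bi-Lipschitz, locally finitely piecewise affine maps with the same boundary values \cite[Thm.~1.1]{DP14}.
\item[(A2)] If in addition the set is polygonal and the boundary values are piecewise affine, the approximations can be taken finitely piecewise affine \cite[Thm.~1.2]{DP14}.
\item[(A3)] A locally finitely piecewise affine homeomorphism of an open set is a limit of diffeomorphisms \cite{MP14}.
\end{itemize}

\begin{thm}\label{thm:approx}
Let $1<p<\infty$.
\begin{enumerate}
\item[(i)] For every bi-Sobolev homeomorphism $u:U\to U'$ of bounded planar domains there are smooth diffeomorphisms $u_k:U\to U'$ with $\Delta(u,u_k)\to0$.
\item[(ii)] If $d\in\{2,3\}$, then for every bi-Sobolev homeomorphism $u:\M_1\to\M_2$ there are PL homeomorphisms $w_k:\M_1\to\M_2$ with $\Delta(u,w_k)\to0$.
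\end{enumerate}
\end{thm}
\begin{proof}
For (i) we may assume that $u$ preserves orientation. Exhaust $U$ by polygonal open sets $\emptyset=U_0\Subset U_1\Subset\cdots$. The compact sets $\overline U_{j+1}\setminus U_j$ have a locally finite family of neighborhoods $O_j\Subset U$, in which any two with indices of equal parity are disjoint. Apply Proposition \ref{prop:remove} in the odd ones and then in the even ones, with summable errors. The result is locally bi-Lipschitz. Next apply (A1) in disjoint thin neighborhoods of the $\partial U_j$, and then (A2) in the sets $U_{j+1}\setminus\overline U_j$, again with summable errors. We conclude by (A3).

For (ii), note first that $C^1$ changes of coordinates preserve convergence in $\Delta$. So do bi-Lipschitz, piecewise $C^1$ changes, provided that the limit and its inverse preserve null sets. If $d=2$, we interpolate $u$ linearly in the arc length of the $\K_i$, on finer and finer partitions. The inverses of these maps are interpolants of $u^{-1}$, and both sequences converge in $W^{1,p}$.

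Let $d=3$. Applying Proposition \ref{prop:remove} successively in finitely many charts, we approximate $u$ by bi-Lipschitz maps. It remains to treat a bi-Lipschitz map $w:\K_1\to\K_2$. The surface $\K_1$ is orientable, so finitely many disjoint simple closed polygons cut it into planar subsurfaces with boundary. We use that a compact planar polyhedral surface with boundary is PL homeomorphic to a polygonal region of $\R^2$. Thin annular neighborhoods of the polygons lie in such surfaces, and so do their images. Hence (A1) allows us to make $w$ piecewise affine near the polygons. The pieces and their images are then planar polyhedral surfaces, the boundary values are piecewise affine, and (A2) applies to each piece.
\end{proof}

To pass from the hypersurfaces to $\Omega$ we need three classical facts, valid for $d\le3$. In them, $\K$ is a closed connected polyhedral hypersurface of $\R^d$.
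\begin{itemize}
\item[(T1)] A homeomorphism of $\Omega$ equal to $\Id$ outside a compact set is a uniform limit of PL homeomorphisms with the same property \cite{Moi77,Ham76}.
\item[(T2)] Let $j$ be a PL embedding of $\K$ into the interior of $\K\times[-1,1]$, homotopic to the inclusion of $\K\times\{0\}$. Then a PL ambient isotopy, fixed on the boundary, carries $j(\K)$ onto $\K\times\{0\}$. This is \cite[Cor.~5.5]{Wal68} for surfaces of positive genus, and follows from the PL Schoenflies theorem \cite{Moi77} for spheres and curves.
\item[(T3)] A PL homeomorphism of $\K$ homotopic to the identity is PL isotopic to it \cite{Eps66}.
\end{itemize}

\begin{lem}\label{lem:top}
Let $d\in\{2,3\}$. There is $r_1\in(0,r_0)$ with the following property. Let $w:\M_1\to\M_2$ be a PL homeomorphism, and let $h$ be a homeomorphism of $\overline\Omega$ with $h=\Id$ on $\partial\Omega$. If $h(\M_1)\subset\N_{r_1}\M_2$ and $\pi_2\circ h|_{\M_1}$ is homotopic to $w$, then $w$ is the restriction of a bi-Lipschitz map in $\B_0$.
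\end{lem}
\begin{proof}
Let $N\cong\K_2\times[-1,1]$ be a PL product neighborhood of $\K_2$ in $\Omega$, and choose $r_1$ with $\N_{r_1}\M_2\subset\tau_2(\operatorname{int}N)$. After composing with the $\tau_i$, we have $w:\K_1\to\K_2$, and $h|_{\K_1}$ is homotopic to $w$ in $\operatorname{int}N$.

Using a collar of $\partial\Omega$, conjugate $h$ by an embedding of $\overline\Omega$ into $\Omega$ which fixes $\K_1\cup N$, and extend by the identity. This makes $h=\Id$ near $\partial\Omega$ without changing it on $\K_1$. By (T1) we may then assume that $h$ is PL.

Apply (T2) to $h\circ w^{-1}$ on each component of $\K_2$. After composing $h$ with a PL homeomorphism supported in $N$, we have $h(\K_1)=\K_2$, and $h\circ w^{-1}$ is homotopic to the identity of $\K_2$. The isotopy given by (T3), run along both halves of $N$, corrects $h$ so that $h=w$ on $\K_1$. A PL homeomorphism equal to $\Id$ outside a compact set is bi-Lipschitz.
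\end{proof}

\section{Scaling limits for symmetric energies}\label{sec:limits}

We return to $p>d$ and consider the two regimes
\begin{gather}
\theta=0,\qquad q>0,\label{eq:H0}\\
0<\theta<p-1,\qquad q>\frac{m(1+\theta)}{p-m}.\label{eq:H1}
\end{gather}
Throughout, $\sigma_k\to0$ and subsequences are not relabelled. We begin with a statement about one half of the energy, in which invertibility plays no role.

\begin{lem}\label{lem:slice}
Assume \eqref{eq:H0} or \eqref{eq:H1}, and let $\phi_k\in W^{1,p}_0(\Omega;\R^d)+\Id$ with $\E_{12}^{\sigma_k}[\phi_k]\le C$. Then
\begin{equation}\label{eq:osc}
\sup_{|t|\le\sigma_k}|\phi_k\circ X_1^t-\phi_k|\to0\quad\text{in }L^p(\M_1).
\end{equation}
Along a subsequence, $\phi_k|_{\M_1}$ converges in $L^p$ to some $u\in W^{1,p}(\M_1;\M_2)$, and
\begin{equation}\label{eq:liminf}
I_{12}[u]\le\liminf_{k\to\infty}\int_\Omega\eta_{\sigma_k}(\dist_1)G_{12}(x,\phi_k,D\phi_k)\dd x.
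\end{equation}
Moreover, for each open interval $J\Subset\{\eta>0\}$ there are $t_k\in\sigma_kJ$ such that
\begin{equation}\label{eq:level}
\phi_k\circ X_1^{t_k}\to u\ \text{ uniformly},\qquad\|\dist_2\circ\phi_k\circ X_1^{t_k}-t_k\|^2_{L^2(\M_1)}\le C\sigma_k^q.
\end{equation}
\end{lem}
\begin{proof}
The volume term gives $\int_\Omega|D\phi_k|^p\le C\sigma_k^{-\theta}$. By H\"older's inequality along normal segments, the $p$-th power of the norm in \eqref{eq:osc} is at most $C\sigma_k^{p-1-\theta}$, which tends to zero.

For $|t|<\sigma_k$ let
\begin{align*}
e_k(t)&:=\int_{\{\dist_1=t\}}G_{12}(x,\phi_k,D\phi_k),\\
b_k(t)&:=\int_{\{\dist_1=t\}}\sigma_k^{-q}|\dist_2\circ\phi_k-t|^2+\sigma_k^{1+\theta}|D\phi_k|^p.
\end{align*}
By the coarea formula, the integral in \eqref{eq:liminf} is $\int\eta_{\sigma_k}e_k\dd t$, and $\int\eta_{\sigma_k}(e_k+b_k)\dd t\le C$. We consider only levels $t$ at which $\phi_k\circ X_1^t$ is in $W^{1,p}(\M_1)$ and obeys the chain rule, which is true of almost all of them. Call a sequence of levels $t_k$ \emph{good} if $e_k(t_k)+b_k(t_k)$ is bounded. Good sequences exist in $\sigma_kJ$ for every $J$ as in the statement, and they satisfy the second part of \eqref{eq:level}.

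Let $t_k$ be good, and put $f_k:=\phi_k\circ X_1^{t_k}$ and $g_k:=\dist_2\circ f_k-t_k$. We claim that $g_k\to0$ uniformly. If $\theta=0$, the $g_k$ are uniformly H\"older continuous and tend to zero in $L^2$, so this is clear. Under \eqref{eq:H1}, Morrey's inequality on $\M_1$ gives, for nearby points,
\[
|g_k(y)-g_k(y')|\le C\sigma_k^{-(1+\theta)/p}|y-y'|^{1-m/p}.
\]
If $|g_k(y)|\ge\eps$, then $|g_k|\ge\eps/2$ on a ball of radius $c_\eps\sigma_k^{(1+\theta)/(p-m)}$. This forces $\sigma_k^{m(1+\theta)/(p-m)}\le C_\eps\sigma_k^q$, which is false for large $k$.

Thus $u_k:=\pi_2\circ f_k$ is defined for large $k$, and $u_k-f_k\to0$ uniformly. Let $B_k$ be the matrix $(\P_2\circ\phi_k)D\phi_k\P_1$ evaluated at $X_1^{t_k}(y)$. By \eqref{eq:geom},
\[
\Dt u_k=\big(\IdM-(\dist_2H_2)\circ f_k\big)\,B_k\,(\IdM+t_kH_1).
\]
Both outer factors tend uniformly to $\IdM$, and $B_k$ is bounded in $L^p$ by \eqref{eq:growth}. Hence $u_k$ is bounded in $W^{1,p}(\M_1;\M_2)$, and \eqref{eq:cont} gives
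\begin{equation}\label{eq:compare}
I_{12}[u_k]=e_k(t_k)+o(1).
\end{equation}
Along a subsequence, $u_k$ converges weakly and uniformly to some $u$. By \eqref{eq:osc}, $\phi_k|_{\M_1}\to u$ in $L^p$. For any other good sequence, the corresponding maps are again bounded in $W^{1,p}$, and by \eqref{eq:osc} they have the same limit. This proves \eqref{eq:level}.

Finally, fix $\lambda>0$ and choose $t_k$ with
\[
e_k(t_k)+\lambda b_k(t_k)\le\int\eta_{\sigma_k}(e_k+\lambda b_k)\dd t.
\]
This sequence is good. By \eqref{eq:compare} and lower semicontinuity, \eqref{eq:liminf} holds up to an error $C\lambda$, and we let $\lambda\to0$.
\end{proof}

\subsection{Fixed volume regularization}

\begin{thm}\label{thm:zero}
Let $d\ge2$, $\theta=0$ and $q>0$. As $\sigma\to0$, the symmetric energies $E^\sigma$ $\Gamma$-converge in $L^p(\Omega;\R^d)$ to
\[
E^0[\phi]:=\begin{cases}I[\phi|_{\M_1}]+V[\phi]&\text{if }\phi\in\B_0\text{ and }\phi|_{\M_1}\in\B_\M,\\+\infty&\text{otherwise.}\end{cases}
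\]
Every sequence of bounded energy has a subsequence which converges, together with the inverses, uniformly and weakly in $W^{1,p}$. Consequently $\inf E^\sigma\to\inf E^0$. If this value is finite, almost minimizers converge along subsequences to minimizers of $E^0$.
\end{thm}
\begin{proof}
If $E^{\sigma_k}[\phi_k]\le C$, then $\phi_k$ and $\phi_k^{-1}$ are bounded in $W^{1,p}$. Along a subsequence they converge weakly, and uniformly on $\overline\Omega$. Their limits are inverse to each other, so $\phi_k\to\phi\in\B_0$. Lemma \ref{lem:slice}, applied to both halves of the energy, shows that $\phi|_{\M_1}\in W^{1,p}(\M_1;\M_2)$ and $\phi^{-1}|_{\M_2}\in W^{1,p}(\M_2;\M_1)$. Hence $\phi|_{\M_1}\in\B_\M$.

The $\liminf$ inequality follows by adding the two inequalities \eqref{eq:liminf} and using the weak lower semicontinuity of both terms of $V$. The $\limsup$ inequality is Lemma \ref{lem:insert}. The last assertions are the usual consequences of $\Gamma$-convergence with compactness.
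\end{proof}

\subsection{Vanishing volume regularization}

When $\theta>0$ the energy gives no uniform control away from the hypersurfaces, so we measure convergence on $\M_1$. For $u\in L^p(\M_1;\R^d)$ put
\[
E^\sigma_{\rm tr}[u]:=\inf\big\{E^\sigma[\phi]\mid\phi\in\B_0,\ \phi|_{\M_1}=u\big\}.
\]

\begin{thm}\label{thm:pos}
Assume \eqref{eq:H1} and $q>2$.
\begin{enumerate}
\item[(i)] Let $d\ge2$ and $E^{\sigma_k}[\phi_k]\le C$. Along a subsequence, $\phi_k|_{\M_1}\to u$ and $\phi_k^{-1}|_{\M_2}\to u^{-1}$ in $L^p$ for some $u\in\B_\M$, and $I[u]\le\liminf_kE^{\sigma_k}[\phi_k]$. For every $u\in\mathcal T$ there are $\phi_\sigma\in\B_0$ with trace $u$ and $E^\sigma[\phi_\sigma]\to I[u]$.
\item[(ii)] Let $d\in\{2,3\}$. Then $E^\sigma_{\rm tr}$ $\Gamma$-converges in $L^p(\M_1;\R^d)$ to the functional equal to $I$ on $\A$ and to $+\infty$ elsewhere, and $\inf E^\sigma\to\inf_\A I$. If $\A\ne\emptyset$, the traces of almost minimizers of $E^\sigma$ converge along subsequences to minimizers of $I$ in $\A$.
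\end{enumerate}
\end{thm}

The condition on $q$ in \eqref{eq:H1} follows from $q>2$ when $d=2$, and when $d=3$ and $\theta\le p-3$. In particular, for $d\le3$, $\theta=1$ and $p\ge d+1$, the only hypothesis is $q>2$.

\begin{proof}
\step{1}{Energy bounds imply invertibility of the limit.}
Let $\psi_k:=\phi_k^{-1}$. Along a subsequence, Lemma \ref{lem:slice} gives limits $u\in W^{1,p}(\M_1;\M_2)$ and $v\in W^{1,p}(\M_2;\M_1)$ of the traces of $\phi_k$ and $\psi_k$. Choose three intervals $J_-,J,J_+\Subset\{\eta>0\}$, in increasing order and with disjoint closures. Take levels as in \eqref{eq:level}: $t_k\in\sigma_kJ$ for $\phi_k$, and $t_k^\pm\in\sigma_kJ_\pm$ for $\psi_k$. Since $q>2$,
\[
\sigma_k^{-1}\big(\dist_1\circ\psi_k\circ X_2^{t_k^\pm}-t_k^\pm\big)\to0\quad\text{in }L^2(\M_2).
\]
Along a further subsequence, this convergence holds at almost every $z\in\M_2$. By \eqref{eq:osc} we may also assume that $\sup_{|t|\le\sigma_k}|\psi_k(X_2^t(z))-v(z)|\to0$ for almost every $z$.

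For such $z$ and large $k$,
\[
\dist_1\big(\psi_k(X_2^{t_k^-}(z))\big)<t_k<\dist_1\big(\psi_k(X_2^{t_k^+}(z))\big).
\]
By the intermediate value theorem there are $s_k\in(t_k^-,t_k^+)$ and $y_k\in\M_1$ with
\[
\psi_k(X_2^{s_k}(z))=X_1^{t_k}(y_k).
\]
The left side tends to $v(z)$, so $y_k\to v(z)$. Applying $\phi_k$ and using the uniform convergence in \eqref{eq:level}, we get
\[
z=\lim_kX_2^{s_k}(z)=\lim_k\phi_k(X_1^{t_k}(y_k))=u(v(z)).
\]
As $u$ and $v$ are continuous, $u\circ v=\Id$. By symmetry $v\circ u=\Id$, so $u\in\B_\M$.

\step{2}{$\liminf$ inequality.}
Adding \eqref{eq:liminf} for $\phi_k$ and for $\psi_k$, and discarding the other terms, gives $I[u]\le\liminf_kE^{\sigma_k}[\phi_k]$.

If $d\le3$ we must also show that $u\in\A$. Compose $\phi_k$ with a homeomorphism supported in $\N_{r_0}\M_1$ which extends $X_1^{t_k}$. This gives homeomorphisms $h_k$ of $\overline\Omega$, fixing $\partial\Omega$, with $h_k|_{\M_1}\to u$ uniformly. By Theorem \ref{thm:approx} there is a PL homeomorphism $w$ close enough to $u$ to be homotopic to it. For large $k$, the maps $w$ and $h_k$ satisfy the hypotheses of Lemma \ref{lem:top}. So $w$ extends to an element of $\B_0$, and $u\in\A$.

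\step{3}{$\limsup$ inequality.}
For $u\in\mathcal T$, Lemma \ref{lem:insert} gives $E^\sigma[\phi_\sigma]\to I[u]$, because $\theta>0$. This completes (i).

Now let $d\le3$ and $u\in\A$, with $h$ as in the definition of $\A$. Theorem \ref{thm:approx} provides PL homeomorphisms $w_j$ with $\Delta(u,w_j)\to0$, and hence $I[w_j]\to I[u]$. For large $j$ they are homotopic to $h|_{\M_1}$, so $w_j\in\mathcal T$ by Lemma \ref{lem:top}. Thus the upper $\Gamma$-limit at $w_j$ is at most $I[w_j]$. Since the upper $\Gamma$-limit is lower semicontinuous, its value at $u$ is at most $I[u]$.

\step{4}{Convergence of minimizers.}
We have $\inf E^\sigma=\inf E^\sigma_{\rm tr}$. The remaining claims follow from the $\Gamma$-convergence just proved and the compactness in (i).
\end{proof}

\subsection{Collapse for weak matching penalties}

The hypothesis $q>2$ was used only in Step 1, to see that the deformed band crosses the band around the target. The next example shows that without it the conclusion can fail. It includes every $0<q\le2$ when $\theta=1$ and $p=d+1$.

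\begin{prop}\label{prop:collapse}
Let $0<q\le2$ and $\theta\ge(p-d)q/2$. In $\Omega=B(0,10)$ let $\M_1=\partial B(-\varrho e_d,\varrho)$ and $\M_2=\partial B(-e_d,1)$, where $0<\varrho\le1$. There are $\phi_\sigma\in\B_0$ such that $\phi_\sigma|_{\M_1}$ and $\phi_\sigma^{-1}|_{\M_2}$ tend uniformly to the constant $0$, and $\limsup_{\sigma\to0}E^\sigma[\phi_\sigma]\le C$ with $C$ independent of $\varrho$. Moreover, for small $\varrho$,
\[
\limsup_{\sigma\to0}\,\inf E^\sigma<\inf_{\B_\M}I.
\]
\end{prop}
\begin{proof}
Put $r:=8\sigma^{q/2}\ge8\sigma$, and take $\sigma$ so small that $r<1$. Let $Z(x):=\lambda(|x|)x/|x|$, where $\lambda$ is continuous, affine on $[0,r]$ and on $[r,2]$, and satisfies $\lambda(0)=0$, $\lambda(r)=1$ and $\lambda(s)=s$ for $s\ge2$. On $\Omega$ we have
\[
|DZ(x)|\le\frac C{\max(|x|,r)},\qquad|DZ^{-1}|\le C,\qquad Z^{-1}(x)=rx\ \text{ for }|x|\le1.
\]
Both bands lie in $\{x_d\le\sigma\}$, and $\lambda(s)/s\le1/r$. So $Z$ maps them into $\{x_d\le1/8,\ |x|\le3\}$. This set is contained in a smooth convex body $K\subset\Omega$ disjoint from $K':=\overline B(e_d/2,1/8)$. Fix a diffeomorphism $R$ of $\Omega$, equal to $\Id$ near $\partial\Omega$, which interchanges $K$ and $K'$. Set
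\[
\phi_\sigma:=Z^{-1}\circ R\circ Z.
\]
Its inverse has the same form, so we estimate only $\E^\sigma_{12}$.

The volume term is at most $C\sigma^\theta r^{d-p}\le C$. On the bands $\phi_\sigma=rR\circ Z$, so there $|\phi_\sigma|\le r$ and $|D\phi_\sigma|\le Cr/\max(|x|,r)$. Since $0\in\M_2$, the matching term is at most $C\sigma^{-q}r^2\le C$. Also $\int\eta_\sigma(\dist_1)|D\phi_\sigma|^p\to0$, so the upper limit of the surface terms is at most $C\mathcal H^m(\M_1)$. This proves the first assertion.

For $u\in\B_\M$, the area formula and H\"older's inequality give
\[
\mathcal H^m(\M_2)\le\mathcal H^m(\M_1)^{1-m/p}\|\Dt u\|_{L^p}^m.
\]
The membrane term alone then yields $I[u]\ge c\varrho^{m-p}-C$, with constants independent of $\varrho$. This tends to infinity as $\varrho\to0$.
\end{proof}

\begin{rem}[Non-symmetric energies]
Under \eqref{eq:H1}, and in every dimension, the functionals $\E_{12}^\sigma$ on $W_0^{1,p}(\Omega;\R^d)+\Id$ $\Gamma$-converge, in the sense of traces, to $I_{12}$ on $W^{1,p}(\M_1;\M_2)$. Compactness and the lower bound are Lemma \ref{lem:slice}. For the upper bound, take one fixed map which sends $X_1^t(y)$ to $X_2^t(u(y))$ for small $|t|$ and is cut off to the identity away from $\M_1$, and compute as in Lemma \ref{lem:insert}. With this notion of convergence, the a priori bound of \cite[Rem.~5]{Igl20} is therefore unnecessary.
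\end{rem}

\begin{rem}[The class $\A$]
Diffeomorphic shapes need not admit an ambient matching. If $\M_1$ bounds a knotted solid torus and $\M_2$ a standard one, then $\A=\emptyset$, and both theorems give $\inf E^\sigma\to+\infty$. A uniform energy bound such as that of \cite[Lem.~3.1]{Igl20} thus needs a hypothesis on the embeddings. For $d\le3$, in the parameter ranges of our theorems, the exact one is $\A\neq\emptyset$, since Theorem \ref{thm:approx} and Lemma \ref{lem:top} then give $\mathcal T\ne\emptyset$.
\end{rem}

\begin{rem}[Remaining cases]
For $\theta>0$ and $d\ge4$, Theorem \ref{thm:pos} determines the $\Gamma$-limit on $\mathcal T$ and outside $\B_\M$, but not on all of $\B_\M\setminus\mathcal T$. Our method would need an analogue of Theorem \ref{thm:approx} on manifolds of dimension $d-1\ge3$. We also do not claim that the parameter range of Theorem \ref{thm:pos} is optimal outside the case $d\le3$, $\theta=1$, $p=d+1$.
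\end{rem}

\end{document}
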